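\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts,times,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\allowdisplaybreaks

\begin{document}
\title[Degree bounds for exponentials]
{New degree bounds in the Brownawell--Waldschmidt theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1957 Schneider asked for a proof that one of $e^e$ and $e^{e^2}$ is
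transcendental. Brownawell and Waldschmidt gave one by showing that the field
generated by two linearly independent pairs $x_1,x_2$ and $y_1,y_2$ and the four
numbers $e^{x_iy_j}$ has transcendence degree at least $2$, provided two
exponentials in the same row are algebraic. It is conjectured that this proviso
can be dropped. We do not prove the conjecture, but under a mild Diophantine
condition we rule out all counterexamples of small degree, with no exponential
assumed to be algebraic. In particular, at least one of $e+\pi$ and
$\pi+e^{\pi^2}$ is irrational, and so is at least one of $e+e^e$ and $e+e^{e^2}$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $x$ be a nonzero complex number. By the Hermite--Lindemann theorem, $x$ and
$e^x$ are not both algebraic. Much less is known about algebraic independence.
It is not known whether either of the triples
\begin{gather}
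e,\quad \pi,\quad e^{\pi^2},\label{eq:triple1}\\
e,\quad e^e,\quad e^{e^2}\label{eq:triple2}
\end{gather}
contains two algebraically independent numbers.

Suppose $x_1,\dots,x_a$ are linearly independent over $\Q$, and likewise
$y_1,\dots,y_b$. The method of Gel'fond \cite{Ge}, as completed by Tijdeman
\cite{Ti71}, shows that two of the numbers $x_i$, $y_j$, $e^{x_iy_j}$ are
algebraically independent whenever $ab>a+b$. See \cite[Chapters 13, 14]{NP} for a
survey. This leaves exactly one case with $a,b\ge2$.

\begin{conj}
\label{conj:main}
Suppose each of the pairs $x_1,x_2$ and $y_1,y_2$ is linearly independent over
$\Q$. Then at least two of the eight numbers
\begin{equation}
x_1,\ x_2,\ y_1,\ y_2,\ e^{x_1y_1},\ e^{x_1y_2},\ e^{x_2y_1},\ e^{x_2y_2}
\label{eq:eight}
\end{equation}
are algebraically independent.
\end{conj}

This is a consequence of Schanuel's conjecture. Taking both pairs equal to
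$(1,\pi i)$ gives \eqref{eq:triple1}, and taking both equal to $(1,e)$ gives
\eqref{eq:triple2}. The eighth problem in Schneider's book \cite{Sc} asks for the
weaker statement that one of $e^e$, $e^{e^2}$ is transcendental. Brownawell and
Waldschmidt solved it independently by proving

\begin{theorem}[{\cite{Br}, \cite{Wa}}]
\label{thm:BW}
Conjecture \ref{conj:main} holds if $e^{x_1y_1}$ and $e^{x_1y_2}$ are algebraic.
\end{theorem}

For example, if $e^{\pi^2}$ is algebraic then $e$ and $\pi$ are algebraically
independent. Theorem \ref{thm:BW} does not exclude even linear relations among the
numbers \eqref{eq:triple1} or \eqref{eq:triple2}. It allows both $e+\pi$ and
$\pi+e^{\pi^2}$ to be rational, and as far as we know this possibility has remained
open.

In this paper we show that any counterexample to Conjecture \ref{conj:main}
satisfying a mild Diophantine condition must involve relations of higher degree. We
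need some notation.

\begin{definition}
\label{def:good}
Let $F\subset\C$ be a finitely generated field of transcendence degree $1$ which
contains the numbers \eqref{eq:eight}.
\begin{enumerate}
\item[(i)] For $f\in F$ let $\deg f=[F:\Q(f)]$ if $f$ is transcendental, and
$\deg f=0$ otherwise. Put $E_{ij}=e^{x_iy_j}$, $d_{ij}=\deg E_{ij}$, and
$$
\kappa=\sqrt{d_{11}d_{22}}+\sqrt{d_{12}d_{21}}.
$$
\item[(ii)] An embedding $\sigma:F\to\C$ is \emph{good} if
$$
\sigma(E_{ij})=\exp\big(\sigma(x_i)\,\sigma(y_j)\big)\qquad(1\le i,j\le2),
$$
and neither $\sigma(x_2/x_1)$ nor $\sigma(y_2/y_1)$ is a Liouville number.
\end{enumerate}
\end{definition}

Liouville numbers are real, so the last condition is automatic for non-real ratios.
In this notation Theorem \ref{thm:BW} says that $\kappa>0$, and Conjecture
\ref{conj:main} says that $F$ does not exist. Our main result lies between the two.

\begin{theorem}
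\label{thm:main}
Suppose each of the pairs $x_1,x_2$ and $y_1,y_2$ is linearly independent over
$\Q$, and let $F$ be as in Definition \ref{def:good}. If $F$ has $g\ge1$ distinct
good embeddings, then
\begin{equation}
\kappa>\tfrac52\,g.
\label{eq:main}
\end{equation}
In particular, if neither $x_2/x_1$ nor $y_2/y_1$ is a Liouville number then
$\kappa>\frac52$, and $\kappa>5$ if in addition $F$ is not real.
\end{theorem}

This settles the linear case of the conjecture for such ratios.

\begin{cor}
\label{cor:linear}
Let $K$ be $\Q$ or an imaginary quadratic field, and let $\theta\in\C$. Suppose
$x_1,x_2,y_1,y_2$ are nonzero elements of $K(\theta)$, and that the ratios $x_2/x_1$
and $y_2/y_1$ are neither rational nor Liouville numbers. Then at least one of the
four numbers $e^{x_iy_j}$ is not of the form
$$
\frac{a\theta+b}{c\theta+d}\qquad(a,b,c,d\in K).
$$
\end{cor}

For the two classical triples we obtain

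\begin{cor}
\label{cor:triples}
\begin{enumerate}
\item[(i)] If $F=\Q(e,\pi,e^{\pi^2})$ has transcendence degree $1$, then
$$
\deg e\cdot\deg e^{\pi^2}\ge7.
$$
\item[(ii)] If $F=\Q(e,e^e,e^{e^2})$ has transcendence degree $1$, then
$$
\deg e^e+\sqrt{\deg e\cdot\deg e^{e^2}}>\tfrac52.
$$
\end{enumerate}
\end{cor}

\begin{example}
\label{ex:main}
Here all rational functions have rational coefficients.
\begin{enumerate}
\item[(i)] If $e+\pi$ or $e\pi$ is rational, then $e^{\pi^2}$ is not a rational
function of $\pi$ of degree at most $6$. Theorem \ref{thm:BW} gives this for degree
$0$.
\item[(ii)] The numbers $e+\pi$ and $\pi+e^{\pi^2}$ do not lie in a common field of
degree at most $2$ over $\Q$.
\item[(iii)] If $e+e^e$ is rational, then $e^{e^2}$ is not a rational function of
$e$ of degree at most $2$. Thus one of $e+e^e$, $e+e^{e^2}$ is irrational.
\item[(iv)] If $\theta>0$ and $\tan\theta=\theta$, then $\theta+\tanh\theta$ and
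$\theta\tanh\theta$ are irrational.
\end{enumerate}
\end{example}

Several ingredients of the proof are known. Interpolation determinants, and the way
we bound them in Proposition \ref{prop:small}, are due to Laurent \cite{La}. The
same balance between repeated Taylor degrees and powers of small errors appears in
the recent proof that $\pi$ has irrationality exponent $2$; see \cite{OAI} and
\cite[Section 2]{Yu}. Laurent and Roy \cite{LR} applied such determinants to
algebraic independence, using the fact that their derivatives are also small. Roy
and Waldschmidt \cite{RW} proved algebraic independence by replacing a
transcendental point of a curve with nearby algebraic points. Proposition
\ref{prop:rank} is a small value estimate of the kind introduced by Tijdeman
\cite{Ti73}.

For Conjecture \ref{conj:main} the analytic and arithmetic estimates have the same
order of magnitude, so the constants decide the outcome. We take the zeros of the
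determinant itself as our algebraic points. We then test each zero against a second
determinant, whose size is adapted to that zero, and we count the contribution of
all its conjugates.

Here is an outline. Section \ref{sec:prelim} collects lemmas on heights, on Hermite
interpolation, and on two concave functions. In Section \ref{sec:matrix} we define
the interpolation matrix and bound the size of its minors. In Section \ref{sec:near}
we show that near a good embedding these minors are very small but not all zero. We
prove Theorem \ref{thm:main} in Section \ref{sec:proof}, and deduce the corollaries
and examples in Section \ref{sec:apps}.

\section{Preliminary Definitions and Results}
\label{sec:prelim}

Until the end of Section \ref{sec:proof} we assume the hypotheses of Theorem
\ref{thm:main}. Implied constants may depend on $F$, on the numbers
\eqref{eq:eight}, and on the $g$ chosen embeddings. We write $u_+=\max(u,0)$ and
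$\log^+u=(\log u)_+$.

\subsection{Points and heights}
Let $C$ be the smooth projective curve over $\Q$ with function field $F$. It need
not be geometrically connected. Let $\mathcal{F}$ be the list \eqref{eq:eight},
regarded as functions on $C$, and let $C^\circ$ be the complement of their poles.

A closed point $\xi$ of degree $d(\xi)$ has $d(\xi)$ complex points $P$ above it,
and we write $P\mid\xi$. For $\xi\in C^\circ$ and $f\in\mathcal{F}$ we put
$$
H_f(\xi)=d(\xi)\,\hgt(f(\xi)),
$$
where $\hgt$ is the absolute logarithmic Weil height.

The remaining complex points of $C$ are the embeddings of $F$ in $\C$. Let
$P_1,\dots,P_g$ be the chosen good ones, and fix a transcendental
$f_0\in\mathcal{F}$. Each $f_0(P_\nu)$ is transcendental, so it is not a branch
value of $f_0$. Hence there are $r_0\in(0,1)$ and disjoint closed neighborhoods
$B_\nu\subset C^\circ(\C)$ of the $P_\nu$ such that $f_0$ maps $B_\nu$
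biholomorphically onto the disc with center $f_0(P_\nu)$ and radius $r_0$. We may
assume that no function in $\mathcal{F}$ vanishes on $B_\nu$. Define
$$
V(P)=
\begin{cases}
\log\dfrac{r_0}{|f_0(P)-f_0(P_\nu)|} & \text{if $P\in B_\nu$,}\\[2mm]
0 & \text{if $P$ lies in no $B_\nu$.}
\end{cases}
$$

\begin{definition}
An element $\Delta\in F$ has \emph{size at most} $(h;(D_f))$ if it is a polynomial
with integer coefficients in the eight elements $f\in\mathcal{F}$, of degree at most
$D_f$ in $f$, such that the sum of the absolute values of the coefficients is at
most $e^h$.
\end{definition}

\begin{lemma}
\label{lem:heights}
Suppose $\Delta\ne0$ has size at most $(h;(D_f))$, and let $D^*=\sum_fD_f$.
\begin{enumerate}
\item[(i)] $\displaystyle\sum_{\xi\in C^\circ}\ord_\xi(\Delta)\,d(\xi)\le\sum_fD_f\deg f$.
\item[(ii)] For each $f\in\mathcal{F}$,
$$
\sum_{\xi\in C^\circ}\ord_\xi(\Delta)\,H_f(\xi)\le h\deg f+O(D^*).
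$$
\item[(iii)] If $\xi\in C^\circ$ and $\Delta(\xi)\ne0$, then
$$
\sum_{P\mid\xi}\log^+\frac1{|\Delta(P)|}\le h\,d(\xi)+\sum_fD_fH_f(\xi).
$$
\item[(iv)] Let $V>0$. If $|\Delta(P)|\le e^{-X}$ for all $P\in B_\nu$ with
$V(P)=V$, then
$$
\sum_{P\in B_\nu}\ord_P(\Delta)\,\min(V(P),V)\ge X-O(h+D^*).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by counting the poles of $\Delta$.

For constant $f$, part (ii) follows from (i). Suppose $f$ is transcendental. Choose
a nonzero $q\in\Z[z]$ such that $q(f)f'$ is integral over $\Z[f]$ for every
$f'\in\mathcal{F}$. Then $\Delta_1=q(f)^{\lfloor D^*\rfloor}\Delta$ is integral over
$\Z[f]$. The functions $q(f)$ and $q(f)f'$ are bounded wherever $f$ is bounded, so
on such a set $|\Delta_1|\le e^{h+O(D^*)}$. The norm of $\Delta_1$ from $F$ to
$\Q(f)$ is $R(f)$ for some nonzero $R\in\Z[z]$, and
\begin{equation}
R(z)=\prod_{f(P)=z}\Delta_1(P),
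\label{eq:norm}
\end{equation}
where the $\deg f$ points $P$ are counted with multiplicity. Thus the logarithmic
Mahler measure of $R$ is at most $h\deg f+O(D^*)$. By Gauss's lemma it is at least
the sum of the heights of the roots of $R$. A root $z$ has multiplicity
$\sum_{f(P)=z}\ord_P(\Delta_1)$. All these orders are nonnegative, and
$\ord_P(\Delta_1)\ge\ord_P(\Delta)$. This gives (ii).

For (iii), we note that
$$
\log^+\frac1{|\Delta(P)|}\le h+\sum_fD_f\log^+|f(P)|-\log|\Delta(P)|.
$$
At each finite place $\mathfrak{p}$ of $\Q(\xi)$ we have
$\log|\Delta(\xi)|_{\mathfrak{p}}\le\sum_fD_f\log^+|f(\xi)|_{\mathfrak{p}}$. We sum
over $P\mid\xi$ and apply the product formula.

For (iv), we use the polynomial $R$ attached to $f_0$. It has integer coefficients
and degree $O(D^*)$, so the mean of $\log|R|$ on any circle of radius $r_0$ is at
least $-O(D^*)$. By \eqref{eq:norm}, the mean of $\log|\Delta|$ on the boundary of
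$B_\nu$ is therefore at least $-O(h+D^*)$. Its mean on the circle $V(P)=V$ is at
most $-X$. By Jensen's formula the difference of these two means is the sum in (iv).
\end{proof}

\subsection{Hermite interpolation}
We write $|\phi|_R$ for the maximum of $|\phi(z)|$ on $|z|\le R$.

\begin{lemma}
\label{lem:hermite}
Fix $c\ge1$ and let $n\ge2$. Let $\mathcal{Z}$ be a set of at most $cn$ points in
the disc $|z|\le c\sqrt n$, with mutual distances at least $n^{-c}$. Suppose each
disc of radius $r$ contains at most $c\sqrt n\,(1+r)$ of them. Give each
$\zeta\in\mathcal{Z}$ a multiplicity $\tau(\zeta)\le cn$. Then for
$\zeta_0\in\mathcal{Z}$ and $0\le t_0<\tau(\zeta_0)$ there is a polynomial $Q$ of
degree less than $\sum\tau(\zeta)$ such that
\begin{enumerate}
\item[(i)] $Q^{(t_0)}(\zeta_0)=1$, and $Q^{(t)}(\zeta)=0$ for all other pairs
$(\zeta,t)$ with $0\le t<\tau(\zeta)$;
\item[(ii)] $|Q|_{c\sqrt n}\le\exp(O_c(n^2))$.
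\end{enumerate}
\end{lemma}

\begin{proof}
Let
$$
\Pi(z)=\prod_{\zeta\ne\zeta_0}\left(\frac{z-\zeta}{\zeta_0-\zeta}\right)^{\tau(\zeta)},
\qquad
Q(z)=\frac{(z-\zeta_0)^{t_0}}{t_0!}\,\Pi(z)\,\Pi^*(z),
$$
where $\Pi^*$ is the Taylor polynomial of $1/\Pi$ at $\zeta_0$ of order
$\tau(\zeta_0)-t_0-1$. Then (i) and the degree bound hold. We have
$$
\log|\Pi|_{c\sqrt n}\le cn\sum_{\zeta\ne\zeta_0}\log\frac{2c\sqrt n}{|\zeta-\zeta_0|}.
$$
The points with $|\zeta-\zeta_0|\le1$ contribute $O(\sqrt n\log n)$ to the sum.
Among the others, $O(2^{-j}n)$ satisfy
$2^{-j-1}<|\zeta-\zeta_0|/(2c\sqrt n)\le2^{-j}$, and each of these contributes
$O(j+1)$. So the sum is $O(n)$.

On $|z-\zeta_0|\le\frac12n^{-c}$ we have $|\Pi(z)|\ge2^{-c^2n^2}$. By Cauchy's
inequalities $|\Pi^*|_{c\sqrt n}\le\exp(O(n^2))$, and (ii) follows.
\end{proof}

\subsection{Two concave functions}
For $v,w>0$ define
$$
S(w,v)=\frac12\sum_{j\ge0}(j+1)(w-jv)_+^2.
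$$
Let $w(v)$ be the solution $w$ of
\begin{equation}
\sum_{j\ge0}(j+1)(w-jv)_+=1,
\label{eq:wdef}
\end{equation}
and put
$$
G(v)=w(v)-S(w(v),v),\qquad v_k=\frac{6}{k(k+1)(k+2)}\quad(k\ge1).
$$
Since $(w-jv)_+\le w$, we have
\begin{equation}
S(w,v)\le\tfrac12w\qquad\text{for $w\le w(v)$.}
\label{eq:Shalf}
\end{equation}

\begin{lemma}
\label{lem:G}
\begin{enumerate}
\item[(i)] Let $\mu$ be the measure on $(0,1]$ which spreads mass $\frac12$
uniformly over each interval $[v_{k+1},v_k]$. Then
$$
G(v)=\int\min(v,u)\,d\mu(u),\qquad G(v_k)=\tfrac14(3k-1)v_k.
$$
In particular $G$ is concave and nondecreasing, $G(v)=\frac12$ for $v\ge1$, and
$G(v)\ge\frac12\min(v,1)$.
\item[(ii)] Let $\psi_0(v)=\min(\frac12\sqrt v,\,G(v))$. Then
$$
\sqrt u\,G(v/u)\ge\psi_0(v)\qquad\text{for $0<v\le u\le1$.}
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We have
$$
\sum_{j<k}(j+1)(k-j)=\frac1{v_k},\qquad
\sum_{j<k}j(j+1)(k-j)=\frac{k-1}{2v_k}.
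$$
By the first identity $w(v_k)=kv_k$, and $w(v)$ is affine on each $[v_{k+1},v_k]$.
For $v\ge1$ we have $w(v)=1$ and $G(v)=\frac12$. By \eqref{eq:wdef},
$\partial S/\partial w=1$ at $w=w(v)$, so that
$$
G'(v)=\sum_{j\ge0}j(j+1)(w(v)-jv)_+.
$$
This is affine on each $[v_{k+1},v_k]$, and $G'(v_k)=\frac12(k-1)$. Also
$0\le G(v)\le w(v)\to0$ as $v\to0$. The integral formula follows. The value of
$G(v_k)$ follows by induction from
$$
G(v_k)-G(v_{k+1})=\tfrac14(2k-1)(v_k-v_{k+1}).
$$

The function $2vG'(v)-G(v)$ is concave on each $[v_{k+1},v_k]$, and equals
$\frac14(k-3)v_k$ at $v_k$. Hence $G(v)/\sqrt v$ is nondecreasing on
$(0,v_3]=(0,\frac1{10}]$. This proves (ii) when $v/u\le\frac1{10}$.

It remains to show that $G(v)\ge\frac12\sqrt v$ on $[\frac1{10},1]$. On
$[\frac1{10},\frac14]$ concavity gives
$$
G(v)\ge\tfrac18+\tfrac34v\ge\sqrt{3v/8}>\tfrac12\sqrt v.
$$
On $[\frac14,1]$ we have
$$
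\tfrac12-G(v)=\tfrac13(1-v)^2\le\tfrac14(1-v)\le\tfrac12(1-\sqrt v),
$$
as required.
\end{proof}

\begin{lemma}
\label{lem:psi}
There is a finite sum
$$
\psi(v)=\sum_{k=1}^{k_0}c_k\min(v,v_k),\qquad c_k\ge0,
$$
such that $\psi\le\psi_0$, $\psi(1)=\frac12$, and
\begin{equation}
\sum_{k=1}^{k_0}c_k\,G(v_k)>0.73.
\label{eq:073}
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi$ be the piecewise linear function with $\psi(0)=0$ which agrees with
$\psi_0$ at $v_{k_0},\dots,v_1$ and is constant for $v\ge1$. Since $\psi_0$ is
concave and nondecreasing, $\psi$ has the stated form and $\psi\le\psi_0$. By Lemma
\ref{lem:G}(i),
$$
\sum_kc_kG(v_k)=\int\psi\,d\mu
\ge\frac14\sum_{k<k_0}\big(\psi_0(v_k)+\psi_0(v_{k+1})\big).
$$
As $k_0\to\infty$ the right side tends to $\frac18+\frac12\sum_{k\ge2}\psi_0(v_k)$.
Now $G(v_k)\ge\frac12\sqrt{v_k}$ if and only if $3(3k-1)^2\ge2k(k+1)(k+2)$, which
holds exactly for $k\le9$. For $2\le k\le9$ the values of $1/v_k$ are
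$$
4,\ 10,\ 20,\ 35,\ 56,\ 84,\ 120,\ 165.
$$
We find that
$$
\sum_{k=2}^9\sqrt{v_k}>1.62,\qquad
\sum_{k\ge10}G(v_k)=\frac32\left(\frac3{11}-\frac1{220}\right)=\frac{177}{440}.
$$
Thus the limit exceeds $\frac18+\frac{1.62}4+\frac{177}{880}>0.731$, and
\eqref{eq:073} holds for large $k_0$.
\end{proof}

We fix this $\psi$, and put $A=\sum_kc_k$. Then $\psi(v)\le Av$ and $A\ge\frac12$.

\section{The interpolation matrix}
\label{sec:matrix}

Fix $0<\eps\le\frac14$. From now on implied constants may also depend on $\eps$.
Choose positive numbers $\alpha_i$, $\beta_j$ with
$\alpha_1\alpha_2=\beta_1\beta_2=1$ and
\begin{equation}
\sum_{i,j}d_{ij}\,\alpha_i\beta_j\le2\kappa+\eps.
\label{eq:scaling}
\end{equation}
This is possible because $\alpha_1\beta_1$ and $\alpha_1\beta_2$ can be prescribed
freely, and $\alpha_2\beta_2$ and $\alpha_2\beta_1$ are their reciprocals.

Let $n$ be a large real number. The columns and rows of our matrix are indexed by
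\begin{align*}
\mathcal{L}&=\left\{(l_1,l_2,k)\in\Z^2\times\Z_{\ge0}\,:\,
\pi\left(\frac{l_1^2}{\alpha_1^2}+\frac{l_2^2}{\alpha_2^2}\right)+\frac k\eps\le n\right\},\\
\mathcal{S}&=\left\{(s_1,s_2,t)\in\Z^2\times\Z_{\ge0}\,:\,
\pi\left(\frac{s_1^2}{\beta_1^2}+\frac{s_2^2}{\beta_2^2}\right)+\frac t\eps\le(1+\eps)n\right\}.
\end{align*}
Let $M=|\mathcal{L}|$. Comparing sums with integrals, we find that as $n\to\infty$,
\begin{equation}
M\sim\frac{\eps n^2}2,\qquad
\sum_{\mathcal{L}}k\sim\frac{\eps n}3M,\qquad
\sum_{\mathcal{L}}\frac{l_i^2}{\alpha_i^2}\sim\frac n{6\pi}M.
\label{eq:means}
\end{equation}
Also $|\mathcal{S}|\sim(1+\eps)^2M$. The sums of $t$ and of $s_j^2/\beta_j^2$ over
$\mathcal{S}$ are asymptotic to $(1+\eps)^3$ times the two sums in \eqref{eq:means}.

We write $l=l_1x_1+l_2x_2$ and $s=s_1y_1+s_2y_2$.

\begin{definition}
Let $\mathcal{M}_n$ be the matrix over $F$ whose entry in row $(s_1,s_2,t)$ and
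column $(l_1,l_2,k)$ is
\begin{equation}
\prod_{i,j}E_{ij}^{\,l_is_j}\cdot
\sum_{r=0}^{\min(k,t)}\binom tr\binom kr\,r!\,s^{k-r}\,l^{t-r}.
\label{eq:entry}
\end{equation}
Multiply this column and this row by
$$
\prod_{i,j}E_{ij}^{\lceil\beta_jl_i^2/(2\alpha_i)\rceil}
\qquad\text{and}\qquad
\prod_{i,j}E_{ij}^{\lceil\alpha_is_j^2/(2\beta_j)\rceil}
$$
respectively, and do so for all columns and rows. An $M\times M$ minor of the
resulting matrix is called a \emph{normalized minor} of $\mathcal{M}_n$.
\end{definition}

We define
$$
U=U(n)=\frac\eps2\,n^2\log n,\qquad h=h(n)=(1+\eps)^3\,\frac\eps3\,n\log n,
$$
and
$$
D_f=D_f(n)=
\begin{cases}
(1+\eps)^3\,\dfrac{\alpha_i\beta_j}{3\pi}\,n & \text{if $f=E_{ij}$,}\\[2mm]
\eps n & \text{if $f=x_i$ or $f=y_j$.}
\end{cases}
$$
Thus $U\sim M\log n$. Let $D=\sum_fD_f\deg f$. By \eqref{eq:scaling},
\begin{equation}
\frac{2Dh}U\le\frac{8\kappa}{9\pi}+c_0\,\eps,
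\label{eq:ratio}
\end{equation}
where $c_0$ is independent of both $n$ and $\eps$.

\begin{prop}
\label{prop:size}
For large $n$, every normalized minor of $\mathcal{M}_n$ has size at most
$(Mh;(MD_f))$.
\end{prop}

\begin{proof}
We have
$$
|l_is_j|\le\frac{\beta_jl_i^2}{2\alpha_i}+\frac{\alpha_is_j^2}{2\beta_j}.
$$
So the exponent of $E_{ij}$ in a normalized entry lies between $0$ and
$$
\alpha_i\beta_j\left(\frac{l_i^2}{\alpha_i^2}+\frac{s_j^2}{\beta_j^2}\right)+2.
$$
The entry has degree at most $t$ in $x_i$ and at most $k$ in $y_j$. The bounds for
the degrees now follow from \eqref{eq:means}.

In \eqref{eq:entry} we have $r!\le n^r$, and the $l_i$, $s_j$ are $O(\sqrt n)$.
Hence the absolute values of the coefficients of the entry sum to at most
$(c\sqrt n)^{k+t}$ for some constant $c$. For a minor, the logarithm of the
corresponding sum is at most
$$
\log M!+\Big(\sum_{\mathcal{L}}k+\sum_{\mathcal{S}}t\Big)\log(c\sqrt n)
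\sim\frac{1+(1+\eps)^3}2\cdot\frac\eps3\,Mn\log n.
$$
This is less than $Mh$ for large $n$.
\end{proof}

\section{Estimates near a good embedding}
\label{sec:near}

In this section $P\in B_\nu$ and $V(P)\ge V\ge n$. We use the letters $x_i$, $y_j$,
$l$, $s$ for the values of these functions at $P$. The holomorphic function
$E_{ij}\exp(-x_iy_j)$ on $B_\nu$ equals $1$ at $P_\nu$. Therefore
$$
E_{ij}(P)=\exp(x_iy_j+\delta_{ij}),\qquad\delta_{ij}=O(e^{-V}).
$$
By Leibniz's rule, the value of \eqref{eq:entry} at $P$ is
\begin{equation}
\exp\Big(\sum_{i,j}\delta_{ij}\,l_is_j\Big)\cdot
\left.\frac{d^t}{dz^t}\left(z^ke^{lz}\right)\right|_{z=s}.
\label{eq:entryP}
\end{equation}
The normalizing factors are nonzero at $P$, and have absolute value $e^{O(n)}$.

\subsection{An upper bound}

\begin{prop}
\label{prop:small}
Let $\Delta$ be a normalized minor of $\mathcal{M}_n$. If $V(P)\ge V\ge n$, then
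$$
\log|\Delta(P)|\le-(1-o(1))\,M\min\big(U\,G(V/U),\ V\log n\big)
$$
as $n\to\infty$, uniformly in $\Delta$, $P$ and $V$.
\end{prop}

\begin{proof}
The minimum equals $\frac12U$ for all $V\ge U$, so we may assume $V\le U$. Let
$\eta_j=\delta_{1j}l_1+\delta_{2j}l_2$. We expand both factors of \eqref{eq:entryP}
in power series. The entry becomes
\begin{equation}
\sum_{m,j_1,j_2\ge0}
\left(s_1^{j_1}s_2^{j_2}\,t!\binom mt s^{m-t}\right)
\left(\frac{\eta_1^{j_1}\eta_2^{j_2}}{j_1!\,j_2!}\,\frac{k!}{m!}\binom mk l^{m-k}\right),
\label{eq:expand}
\end{equation}
where the first bracket is $0$ for $m<t$ and the second is $0$ for $m<k$. The first
bracket depends only on the row and the second only on the column. We call
$(m,j_1,j_2)$ a \emph{label}, and write $j=j_1+j_2$. For a suitable constant $c$,
the product of the maxima of the absolute values of the two brackets is at most
$$
e^{O(n\log n)}\,2^{-m-j}\,\frac{(cn)^{m+j}\,e^{-jV}}{m!\,j_1!\,j_2!}
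\le e^{O(n\log n)}\,2^{-m-j}\,e^{-b_m-jV},
\qquad b_m:=\log\frac{m!}{(cn)^m}.
$$
We apply the Cauchy--Binet formula to \eqref{eq:expand}. The sum of $2^{-m-j}$ over
all labels is $8$, and $\log M!=O(M\log n)$. Hence
\begin{equation}
\log|\Delta(P)|\le O(Mn\log n)-\min\sum(b_m+jV),
\label{eq:CB}
\end{equation}
where the minimum is over all sums of $M$ terms with distinct labels. For every
$W>0$, such a sum is at least
\begin{equation}
MW-\sum_{\text{all labels}}(W-b_m-jV)_+.
\label{eq:dual}
\end{equation}

Let $v=V/U$, and take
$$
W=\min\big(w(v)U,\ V\log^2n\big),\qquad w=W/U.
$$
We claim that $n\log n=o(W)$. This is clear if $W=V\log^2n$. Otherwise
$w(v)\le v\log^2n$. Then \eqref{eq:wdef} gives $1\le w(v)(1+\log^2n)^2$, and the
claim again follows.

Since $b_m\ge-cn$, only labels with $j\le\log^2n+c$ contribute to \eqref{eq:dual}.
Those with $m\le n^2/\log^5n$ are $o(M)$ in number, and each contributes at most
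$W+cn\le2W$. For larger $m$ we have
$$
b_m\ge m\log\frac m{ecn}\ge(1-o(1))\,m\log n.
$$
There are $j+1$ pairs $(j_1,j_2)$ for each $j$. So the sum in \eqref{eq:dual} is at
most
$$
o(MW)+\frac{1+o(1)}{2\log n}\sum_{j\ge0}(j+1)(W-jV)_+^2
=o(MW)+MU\,S(w,v),
$$
where we have used $U\sim M\log n$ and \eqref{eq:Shalf}. By \eqref{eq:CB} and
\eqref{eq:Shalf},
$$
\log|\Delta(P)|\le-(1-o(1))\,MU\,\big(w-S(w,v)\big).
$$
If $w=w(v)$ then $w-S(w,v)=G(v)$. Otherwise
$U(w-S(w,v))\ge\frac12V\log^2n\ge V\log n$.
\end{proof}

\subsection{Non-vanishing}

\begin{prop}
\label{prop:rank}
If $n$ is large and $V(P)\ge(1+\eps)U$, then $\mathcal{M}_n(P)$ has rank $M$. This
includes the case $P=P_\nu$.
\end{prop}

\begin{proof}
Let $V=(1+\eps)U$. At $P_\nu$ the ratio $y_2/y_1$ is neither rational nor a
Liouville number. So the values of $s$ at $P_\nu$ are separated by a fixed negative
power of $n$, and the same is true at $P$. For each $s_2$, a disc of radius $r$
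contains $s$ for $O(1+r)$ values of $s_1$. Thus Lemma \ref{lem:hermite} applies,
with a suitable $c$, to the points $s$ with the multiplicities given by
$\mathcal{S}$. In the same way it applies to the points $l$ with the multiplicities
given by $\mathcal{L}$. Let $R=c\sqrt n$.

Suppose the columns of $\mathcal{M}_n(P)$ satisfy a linear relation with
coefficients $p_{l,k}$, where $\max|p_{l,k}|=1$. Define
$$
\phi(z)=\sum_{\mathcal{L}}p_{l,k}\,z^ke^{lz}.
$$
The first factor in \eqref{eq:entryP} is $1+O(ne^{-V})$, so that
$$
|\phi^{(t)}(s)|\le e^{-V+O(n\log n)}\qquad\text{for $(s_1,s_2,t)\in\mathcal{S}$.}
$$
Let $N=|\mathcal{S}|$, and let $I$ be the polynomial of degree less than $N$ with
these same derivatives. By Lemma \ref{lem:hermite}, $|I|_R\le e^{-V+O(n^2)}$. The
function $\phi-I$ has at least $N$ zeros in $|z|\le R$, so the maximum principle
gives
$$
|\phi-I|_R\le\left(\frac2{n-1}\right)^N\big(|\phi|_{nR}+|I|_{nR}\big).
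$$
Here $|\phi|_{nR}\le e^{O(n^2)}$ and $|I|_{nR}\le n^N|I|_R$. Since
$N\log n\sim(1+\eps)^2U$, we obtain
\begin{equation}
|\phi|_R\le\exp\big(-(1+\eps)U+O(n^2)\big).
\label{eq:phiupper}
\end{equation}

Now choose $(l_0,k')$ with $|p_{l_0,k'}|=1$. Let $Q(z)=\sum_{m<M}q_mz^m$ be the
polynomial of Lemma \ref{lem:hermite} for the points $l$ and the pair $(l_0,k')$.
The $m$th derivative of $z^ke^{lz}$ at $0$ equals the $k$th derivative of $z^m$ at
$l$. Therefore
$$
\sum_{m<M}q_m\,\phi^{(m)}(0)=\sum_{\mathcal{L}}p_{l,k}\,Q^{(k)}(l)=p_{l_0,k'}.
$$
By Cauchy's inequalities,
$$
1\le|Q|_R\,|\phi|_R\sum_{m<M}\frac{m!}{R^{2m}}\le e^{O(n^2)}\,n^M\,|\phi|_R,
$$
since $M\le n^2$ and $R^2\ge n$. As $M\log n\sim U$ and $n^2=o(U)$, this contradicts
\eqref{eq:phiupper}.
\end{proof}

\section{Main degree bound}
\label{sec:proof}

\subsection{An inequality for closed points}
For a closed point $\xi\in C^\circ$ we define
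$$
T_n(\xi)=h(n)\,d(\xi)+\sum_fD_f(n)\,H_f(\xi).
$$
The next result limits how many conjugates of $\xi$ can be close to the good
embeddings, and how close they can be.

\begin{prop}
\label{prop:closed}
If $n$ is large, then for every closed point $\xi\in C^\circ$,
$$
U\sum_{P\mid\xi}\psi\big(V(P)/U\big)\le(1+\eps)^2\,T_n(\xi).
$$
\end{prop}

\begin{proof}
All estimates below are uniform in $\xi$. The points with $V(P)<n$ contribute at
most $An\,d(\xi)=o(T_n(\xi))$. So we may assume that
$$
V_1:=\max_{P\mid\xi}V(P)\ge n.
$$
Define $n'\le n$ by
$$
U':=U(n')=\min\left(U,\ \frac{V_1}{1+\eps}\right),
$$
and let $\rho=n'/n$. We note that $n'\to\infty$ with $n$, and that
$T_{n'}(\xi)\le\rho\,T_n(\xi)$.

By Proposition \ref{prop:rank}, some normalized minor of $\mathcal{M}_{n'}$ is
nonzero at a point $P\mid\xi$ with $V(P)=V_1$. It is then nonzero at $\xi$. We apply
Propositions \ref{prop:size} and \ref{prop:small} and Lemma \ref{lem:heights}(iii)
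to this minor, and divide by the number of columns. This gives
\begin{equation}
\sum_{\substack{P\mid\xi\\V(P)\ge n}}
\min\big(U'G(V(P)/U'),\ V(P)\log n'\big)\le(1+o(1))\,\rho\,T_n(\xi).
\label{eq:liou}
\end{equation}
It therefore suffices to show that for $n\le V\le V_1$,
\begin{equation}
\min\big(U'G(V/U'),\ V\log n'\big)\ge\frac{1-o(1)}{1+\eps}\,\rho\,U\psi(V/U).
\label{eq:compare}
\end{equation}
For large $n$ we have $V\log n'\ge AV\ge U\psi(V/U)$. The other term in the minimum
is handled according to the size of $\rho$.

\medskip
\noindent
CASE 1. $\rho\le1/(4A)$. Then $n'<n$, so that $U'=V_1/(1+\eps)\ge\frac12V$. By Lemma
\ref{lem:G}(i),
$$
U'G(V/U')\ge\tfrac12\min(V,U')\ge\tfrac14V\ge\rho AV\ge\rho\,U\psi(V/U).
$$

\medskip
\noindent
CASE 2. $\rho>1/(4A)$. Then $u:=U'/U=(1+o(1))\rho^2$. Let $v=V/U$ and
$v'=\min(v,u)$. From the definition of $U'$ we have $v'\ge\min(v,1)/(1+\eps)$. The
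function $\psi$ is concave, nondecreasing, zero at $0$, and constant on
$[1,\infty)$. Hence $\psi(v')\ge\psi(v)/(1+\eps)$. By Lemma \ref{lem:G}(ii),
$$
U'G(V/U')=Uu\,G(v'/u)\ge U\sqrt u\,\psi(v')\ge\frac{\sqrt u}{1+\eps}\,U\psi(v).
$$

\medskip
\noindent
Thus \eqref{eq:compare} holds in both cases.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $n$ be large. By Proposition \ref{prop:rank} with $P=P_1$, the matrix
$\mathcal{M}_n$ has a nonzero normalized minor $\Delta$. We estimate
$$
\Sigma=U\sum_{P\in C^\circ(\C)}\ord_P(\Delta)\,\psi\big(V(P)/U\big)
$$
from both sides.

First we apply Proposition \ref{prop:small} and Lemma \ref{lem:heights}(iv) with
$V=v_kU$, for $1\le k\le k_0$. Since $h$ and the $D_f$ are $o(U)$, we get
$$
\sum_{P\in B_\nu}\ord_P(\Delta)\,\min(V(P),v_kU)\ge(1-o(1))\,MU\,G(v_k).
$$
We multiply by $c_k$ and sum over $k$ and $\nu$. By \eqref{eq:073},
\begin{equation}
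\Sigma\ge0.73\,g\,MU
\label{eq:lower}
\end{equation}
for large $n$.

On the other hand, every zero of $\Delta$ lies above a closed point. By Proposition
\ref{prop:closed} and Lemma \ref{lem:heights}(i), (ii),
\begin{align}
\Sigma&\le(1+\eps)^2\sum_{\xi\in C^\circ}\ord_\xi(\Delta)\,T_n(\xi)
\label{eq:upper}\\
&\le(1+\eps)^2\Big(h\cdot MD+\sum_fD_f\,\big(Mh\deg f+O(Mn)\big)\Big)\nonumber\\
&=(1+\eps)^2\,M\,\big(2Dh+O(n^2)\big).\nonumber
\end{align}
We compare \eqref{eq:lower} with \eqref{eq:upper}, divide by $MU$, and let
$n\to\infty$. By \eqref{eq:ratio},
$$
0.73\,g\le(1+\eps)^2\left(\frac{8\kappa}{9\pi}+c_0\,\eps\right).
$$
Letting $\eps\to0$ gives
$$
\kappa\ge0.73\cdot\frac{9\pi}8\,g>2.57\,g,
$$
which proves \eqref{eq:main}.

Finally, suppose neither $x_2/x_1$ nor $y_2/y_1$ is a Liouville number. Then the
inclusion $F\subset\C$ is good, and so is its complex conjugate. These embeddings
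are distinct when $F$ is not real.
\qed

\section{Applications}
\label{sec:apps}

\subsection{Proof of Corollary \ref{cor:linear}}
Suppose all four exponentials have the stated form. Then $\theta$ is transcendental,
by the Hermite--Lindemann theorem applied to $x_1y_1$. Take $F=K(\theta)$. If $K=\Q$
then each $d_{ij}\le1$, so that $\kappa\le2$. If $K$ is imaginary quadratic then
each $d_{ij}\le2$, so that $\kappa\le4$, and $F$ is not real. Both cases contradict
Theorem \ref{thm:main}.
\qed

\subsection{Proof of Corollary \ref{cor:triples}}
For (i) we take both pairs equal to $(1,\pi i)$, and apply Theorem \ref{thm:main} to
the non-real field $F(i)$. Here
$$
E_{11}=e,\qquad E_{12}=E_{21}=-1,\qquad E_{22}=e^{-\pi^2}.
$$
Degrees in $F(i)$ are twice those in $F$. Hence
$2\sqrt{\deg e\cdot\deg e^{\pi^2}}>5$, and the integer $\deg e\cdot\deg e^{\pi^2}$
is at least $7$.

For (ii) we take both pairs equal to $(1,e)$, so that
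$$
E_{11}=e,\qquad E_{12}=E_{21}=e^e,\qquad E_{22}=e^{e^2}.
$$
Euler's continued fraction $e=[2;1,2,1,1,4,1,\dots]$ shows that $e$ is not a
Liouville number. Thus $\kappa>\frac52$.
\qed

\subsection{Verification of Example \ref{ex:main}}
If (i) were false we would have $F=\Q(\pi)$, $\deg e=1$ and $\deg e^{\pi^2}\le6$. If
(ii) were false we would have $F\subset K(\pi)$ with $[K:\Q]\le2$, and both degrees
would be at most $2$. Each of these contradicts Corollary \ref{cor:triples}(i).
Statement (iii) follows from Corollary \ref{cor:triples}(ii), since
$1+\sqrt2<\frac52$.

For (iv) we apply Corollary \ref{cor:linear} with $K=\Q(i)$ and the pairs $(1,i)$
and $(2\theta,2i\theta)$. The exponentials are
$$
e^{\pm2\theta}=\frac{1\pm\tanh\theta}{1\mp\tanh\theta},\qquad
e^{2i\theta}=\frac{1+i\theta}{1-i\theta}.
$$
So $\tanh\theta$ cannot equal $r-\theta$ or $r/\theta$ with $r\in\Q$.

\section{Concluding remarks}
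We have replaced the inequality $\kappa>0$ of Brownawell and Waldschmidt by
$\kappa>\frac52g$. This disposes of the linear case of Conjecture \ref{conj:main}
and of some cases of higher degree, when the two ratios are not Liouville numbers.
The conjecture itself remains open. Our argument cannot reach it, because the
quotient $2Dh/U$ in \eqref{eq:ratio} does not tend to $0$ with $n$.

The condition on Liouville numbers is used only to separate the interpolation points
in Proposition \ref{prop:rank}. It is not needed in Theorem \ref{thm:BW}, and we
would like to know whether it can be removed here. A natural next case is to show
that $e^e$ and $e^{e^2}$ are not both rational functions of $e$ of degree $2$. This
would require a constant larger than $2+\sqrt2$ in place of $\frac52$.

\end{document}
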